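\documentclass[12pt,oneside,a4paper,leqno]{article}
\usepackage{geometry}
\usepackage{amsfonts,amssymb,amsmath,amsthm}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theoAA}{Theorem}
\renewcommand{\thetheoAA}{\Alph{theoAA}}
\swapnumbers
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{propo}[equation]{Proposition}
\theoremstyle{definition}
\newtheorem{defi}[equation]{Definition}
\newtheorem{example}[equation]{Example}
\theoremstyle{remark}
\newtheorem{remark}[equation]{Remark}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\TT}{\mathbb{T}}
\newcommand{\ii}{\mathrm{i}}
\newcommand{\eps}{\varepsilon}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cD}{\mathcal{D}}
\DeclareMathOperator{\ind}{ind}
\DeclareMathOperator{\re}{Re}
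\DeclareMathOperator{\im}{Im}

\begin{document}
\title{Spectrally stable choreographies\\ with arbitrarily many bodies}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Symmetry constraints have produced many periodic orbits of the Newtonian
$n$-body problem, but very few of them are known to be stable. We prove that
for every $k\geq 2$ there are infinitely many choreographies of $2^k$ equal
masses whose Floquet multipliers, for perturbations in space, all lie on the
unit circle. More generally, spectrally stable equivariant orbits exist, for
all compatible masses, for every symmetry group of cyclic type with trivial
core whose transitive components have cardinalities that are powers of two.
The orbits are obtained by doubling transitive components and minimizing a
reduced action over a torus of phases.
\end{abstract}

\section{Introduction and main results}
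\label{sec:intro}

The figure-eight orbit of three equal masses, found numerically by C.~Moore
\cite{moore} and proved to exist by A.~Chenciner and R.~Montgomery \cite{CM},
has two unexpected features. It is a \emph{choreography}: the bodies travel
along one closed curve at equal time intervals. And it is linearly stable, as
C.~Sim\'o discovered; in the plane this was verified with the help of a
computer by T.~Kapela and Sim\'o \cite{KS} and by G.~Roberts \cite{roberts}.

The first feature has grown into a general theory. D.~Ferrario and
S.~Terracini \cite{FT} gave conditions on a symmetry group under which
equivariant action minimizers exist and have no collisions. Ferrario
\cite{ferrario} showed how to assemble such groups from transitive components,
and proposed to read the properties of the orbits from these components. Large
families of symmetric orbits are now available, by proof or by computation
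\cite{CGMS,simo,yu,factory}.

The second feature has remained exceptional. The other choreographies in the
numerical survey \cite{simo} were found to be unstable, and so were the
polyhedral orbits examined by M.~Fenucci and G.~Gronchi \cite{FG}. For four
bodies, T.~Ouyang and Z.~Xie \cite{OX} obtained choreographies which are
numerically stable, and Z.~Meng \cite{meng} has recently treated the linear
stability of double-double orbits by index theory. To our knowledge no
choreography with more than four bodies has been proved to be spectrally
stable.

The aim of this article is to show that spectrally stable choreographies exist
with arbitrarily many bodies. Recall that a periodic solution is
\emph{spectrally stable} if all its Floquet multipliers have modulus one. We
allow all perturbations in $\RR^3$, symmetric or not, with the centre of mass
kept at the origin. Solutions are counted up to similarities, time translations
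and relabelling.

\begin{theoAA}\label{theo:A}
For every $k\geq2$ the Newtonian problem of $2^k$ equal masses has infinitely
many collisionless choreographies which are spectrally stable. Along each of
them all solutions of the linearized equations are $O(|t|)$ as $|t|\to\infty$,
and the bounded ones form a subspace of codimension at most $k$.
\end{theoAA}

The bound $O(|t|)$ is the best possible for a periodic orbit, because scaling
changes the period. The choreographic group is transitive. For other groups it
suffices to look at the transitive decomposition; the terms used here are
recalled in section~\ref{sec:symm}.

\begin{theoAA}\label{theo:B}
Let $n\geq3$, let the masses be arbitrary positive numbers, and let $G$ be a
symmetry group of cyclic type with trivial core. If the cardinality of each
transitive component of $G$ is a power of two (possibly $1$), then there are
infinitely many collisionless $G$-equivariant periodic solutions along which
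all solutions of the linearized equations are $O(|t|)$. In particular they are
spectrally stable.
\end{theoAA}

No coercivity assumption is made, no mass has to be dominant, and the proof
uses no numerical computation. The trivial group gives infinitely many
spectrally stable periodic orbits for all $n\geq 3$ and all masses. We do not
claim nonlinear stability, nor that the orbits are nondegenerate; see
\ref{rem:last}.

The construction replaces, again and again, the bodies of a transitive
component by tight binaries. Inserting a binary in a periodic orbit is a
classical idea, going back to Hill's lunar theory; see K.~Meyer \cite{meyer},
M.~Fontaine and C.~Garc\'{\i}a-Azpeitia \cite{FGA}, and E.~Kudryavtseva
\cite{kudr}, who also gives stability conditions for planetary systems with
satellites. We borrow the reduction to a torus from Birkhoff and Lewis
\cite{BL}, and the use of indices to locate multipliers from Bott \cite{bott}
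and from Ballmann, Thorbergsson and Ziller \cite{BTZ}. The relation between
stability and extrema of an averaged potential goes back to Poincar\'e; compare
R.~Moeckel \cite{moeckel}.

There are two obstacles. First, the binaries of one component are in exact
resonance, and the symmetry prescribes their relative phases. These phases must
be stable for the weak coupling between the binaries. The leading part of that
coupling is very degenerate, but the next term turns out to be a sum of
squares. This settles every step except the one from four to eight bodies,
where the sum vanishes and a tidal effect of higher order decides. Second, the
phases between different generations of binaries are not determined at any
order of averaging, so that we cannot assume the orbit of one step to be
nondegenerate when making the next. We therefore carry a whole torus through
the induction and minimize on it. At a minimum, degenerate or not, the Morse
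index is known, and this is enough to count the multipliers.

Section 2 contains the index criterion, and section 3 the inductive hypothesis.
In section 4 we insert the binaries and compute a normal form. The inductive
step is proved in section 5 under a condition on the relative phases. In
section 6 this condition is verified and the theorems are deduced. Section 7
gives some examples.

\section{Preliminaries and notation}
\label{sec:prelim}

Let $L\colon(X,P)\mapsto(L_{11}X+L_{12}P,\ L_{21}X+L_{22}P)$ be a real linear
symplectic map of $\RR^D\times\RR^D$. We call it a \emph{twist} if $L_{12}$ is
invertible. In this case, for $\zeta\in\CC\smallsetminus0$, put
\[
Q_\zeta=L_{22}L_{12}^{-1}+L_{12}^{-1}L_{11}
-\zeta L_{12}^{-1}-\zeta^{-1}(L_{12}^{-1})^T .
\]
The symplectic relations show that $Q_\zeta$ is Hermitian for $|\zeta|=1$, and
that
\begin{equation}\label{eq:Q}
L(X,P)=(\zeta X,P')\quad\Longrightarrow\quad Q_\zeta X=\zeta^{-1}P'-P .
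\end{equation}
For $|\zeta|=1$ let $\ind(\zeta)$ be the number of strictly negative
eigenvalues of $Q_\zeta$. We have $\ind(\bar\zeta)=\ind(\zeta)$. A linear change
of $X$, with the dual change of $P$, does not affect $\ind$.

We fix a power $N$ of two, the group $Z$ of $N$-th roots of unity, and an angle
$\beta$ such that
\begin{equation}\label{eq:beta}
e^{2\ii\beta}\notin Z .
\end{equation}
The sets $Z$, $e^{\ii\beta}Z$, $e^{-\ii\beta}Z$ are then disjoint. Fix a small
$\delta>0$ such that the closed arcs of length $2\delta$ centred at their
points are disjoint. The ends of these arcs and the points of $Z$ are called
\emph{test points}. For a twist $L$ define
\begin{align*}
\nu(L)={}&\sum_{\zeta\in Z}
\bigl(\ind(\zeta e^{\ii\delta})+\ind(\zeta e^{-\ii\delta})-2\ind(\zeta)\bigr)\\
&+2\sum_{\zeta\in e^{\ii\beta}Z}
\bigl(\ind(\zeta e^{-\ii\delta})-\ind(\zeta e^{\ii\delta})\bigr).
\end{align*}
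This number is additive under direct sums.

\begin{lemma}\label{nr:test}
Assume that $\nu(L)=2D$ and that $Q_\zeta$ is invertible at all test points
$\zeta\neq1$. Then the eigenvalues of $L$ have modulus one. Those different
from $1$ are semisimple, and the Jordan blocks of the eigenvalue $1$ have size
at most two.
\end{lemma}
\begin{proof}
By \eqref{eq:Q}, $L-\zeta$ sends $(X,\ L_{12}^{-1}(\zeta-L_{11})X+P_1)$ to
$(L_{12}P_1,\ \zeta Q_\zeta X+(L_{22}-\zeta)P_1)$. Hence on the unit circle
\begin{equation}\label{eq:res}
\det(L-\zeta)=\pm\zeta^D\det L_{12}\det Q_\zeta,\qquad
\|(L-\zeta)^{-1}\|\leq C(1+\|Q_\zeta^{-1}\|).
\end{equation}
By Rellich's theorem \cite[II.6]{kato} the eigenvalues of the analytic
Hermitian family $Q_{e^{\ii\theta}}$ can be labelled as real analytic functions
$q_1,\dots,q_D$ of $\theta\in[-\delta,2\pi-\delta]$. Say that $q_j$
\emph{switches} between two consecutive test points if it is negative at
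exactly one of them. The total number of switches is at least $\nu(L)=2D$.

Cut the interval at all test points except $\theta=0$. No $q_j$ vanishes at an
end of a piece. If $q_j$ switches once on a piece, it has a zero there. If it
switches twice, the piece is $[-\delta,\delta]$, and $q_j$ has a zero in it and
equal signs at its ends; so it has at least two zeros there, counted with
multiplicity. By \eqref{eq:res} there are at most $2D$ zeros in all. Therefore
on each piece each $q_j$ has exactly as many zeros as switches, and all
eigenvalues of $L$ are on the circle. A multiple zero of $q_j$ must be double
and must be its only zero in $[-\delta,\delta]$; as there are two switches, it
is $\theta=0$. By \eqref{eq:res} the poles of the resolvent are thus simple,
except for a pole of order at most two at $1$.
\end{proof}

We identify the horizontal plane with $\CC$. Near the direct unit circle of the
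Kepler problem $\hat u''=-\hat u/|\hat u|^3$ we use the Poincar\'e variables
$(\Lambda,\lambda,w)\in\RR\times\RR/2\pi\ZZ\times\CC$ (see \cite{fejoz}). Here
$\Lambda^2$ is the semimajor axis, $\lambda$ the mean longitude, $\arg w$ the
longitude of the pericentre and $\Lambda-|w|^2/2$ the angular momentum. These
variables are analytic, the symplectic form is
$d\Lambda\wedge d\lambda+d\im w\wedge d\re w$, and the energy is
$-1/(2\Lambda^2)$. The rotation by $\theta$ sends them to
$(\Lambda,\lambda+\theta,e^{\ii\theta}w)$, and
\begin{equation}\label{eq:kepler}
\hat u=\Lambda^2e^{\ii\lambda}\Bigl(1+\Lambda^{-1/2}
\bigl(\tfrac12\bar we^{\ii\lambda}-\tfrac32we^{-\ii\lambda}\bigr)
+O(|w|^2)\Bigr).
\end{equation}

\section{Symmetry groups and reduced action}
\label{sec:symm}

Let $\TT=\RR/T\ZZ$. As in \cite{FT,ferrario}, a \emph{symmetry group} is a
finite subgroup $G$ of $O(\TT)\times O(3)\times\Sigma_n$ whose permutations
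preserve the masses. A loop $x$ is \emph{equivariant} if
$x_{si}(\tau t)=\rho x_i(t)$ for all $(\tau,\rho,s)\in G$. The
\emph{transitive components} are the orbits of $G$ in the index set, and the
\emph{core} is the kernel of the action on $\TT$. The group is of \emph{cyclic
type} if it contains no time reflection.

We shall look for planar solutions of Newton's equations such that
\begin{equation}\label{eq:equi}
x_i(t+1)=e^{\ii\beta}x_{\sigma i}(t),
\end{equation}
where $\sigma$ is a mass-preserving permutation with $\sigma^N=1$. This is
enough for the groups of Theorem~\ref{theo:B}. Indeed, such a group is
generated by one element $(\tau,\rho,\sigma^{-1})$, with $\tau t=t+T/|G|$, and
the order $N$ of $\sigma$ is a power of two. The isometry $\rho$ acts on some
plane, which we take as the horizontal one, as a rotation by an angle
$\beta_0$. The $2N+1$ solutions of $(2N+1)\beta\equiv\beta_0$ mod $2\pi$ give
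distinct values of $e^{2\ii\beta}$, so one of them satisfies \eqref{eq:beta}.
Then \eqref{eq:equi} implies $x_i(t+2N+1)=\rho x_{\sigma i}(t)$, and after a
Newtonian scaling $x$ is $T$-periodic and $G$-equivariant.

The planar phase space of centred collisionless states has dimension $2D$, with
$D=2(n-1)$. Let $g$ act on positions and momenta by
$(gx)_i=e^{\ii\beta}x_{\sigma i}$, and let $F$ be the time-one map of the flow
followed by $g^{-1}$. The solutions of \eqref{eq:equi} correspond to the fixed
points of $F$. Write $\Theta^k=(\RR/2\pi\ZZ)^k$.

\begin{defi}\label{defi:torus}
Let $\cU$ be an open set of the phase space with smooth canonical coordinates
$X=(\phi,y)\in\Theta^k\times\RR^{D-k}$ and $P=(I,Y)$, in which it is the
product of $\Theta^k$ and a convex set. A \emph{phase torus} is a smooth graph
$\cT\subset\cU$ over $\Theta^k$, with $F(\cT)\subset\cU$, at all points of
which
\begin{enumerate}
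\item $X\circ F=X$ and $Y\circ F=Y$;
\item $dF$ is a twist, and the restriction of the form $Q_1$ to the
$y$-directions is nondegenerate. Its index is denoted by $\ind\cT$.
\end{enumerate}
\end{defi}

By \eqref{eq:Q}, the second condition implies that the equations in the first
have an invertible differential with respect to $(y,P)$.

Let $\varpi$ be the Liouville form. Then $F^*\varpi-\varpi$ is the differential
of the Lagrangian action over $[0,1]$. On $\cU$ the forms $\varpi$ and $P\,dX$
differ by an exact form and a constant combination of the $d\phi_j$. It follows
that on $\cT$
\[
(I\circ F-I)\cdot d\phi=df
\]
for a function $f\colon\Theta^k\to\RR$, the \emph{reduced action}. Its critical
points are fixed points of $F$. The solutions issuing from its absolute minimum
points will be called the \emph{minimal orbits} of $\cT$. At such a point
\begin{equation}\label{eq:index}
\ind(1)=\ind\cT,\qquad \dim\ker Q_1\leq k .
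\end{equation}
To see this, take a local generating function $S(X,X')$ of $F$, so that
$dS=P'dX'-P\,dX$. The function $S(X,X)$ has Hessian $Q_1$. Along $\cT$ its
$y$-derivative vanishes, and it agrees with $f$ up to a constant. So the Schur
complement of the $y$-block of $Q_1$ is the Hessian of $f$, which is
nonnegative.

Along a planar solution the linearized equations split into a horizontal and a
vertical part. The vertical one is
\begin{equation}\label{eq:vert}
\ddot h_i=\sum_{j\neq i}m_j\frac{h_j-h_i}{|x_j-x_i|^3},
\qquad \sum_i m_ih_i=0 .
\end{equation}
If $x$ satisfies \eqref{eq:equi}, the real operator
$(\cM h)_{\sigma i}(t)=h_i(t+1)$ acts on the complex solutions of
\eqref{eq:vert} and preserves the conserved Hermitian form
$\im\sum m_i\bar h_i\dot h_i$.

\begin{defi}\label{defi:stable}
A phase torus is \emph{stable} if each of its minimal orbits has the following
properties.
\begin{description}
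\item[(H)] $L=dF$ satisfies the hypotheses of \ref{nr:test}.
\item[(V)] The spectral subspace of $\cM$ for the eigenvalues at distance less
than $\delta/2$ from $e^{\ii\beta}Z$ has dimension $n-1$, and the Hermitian
form is positive definite on it.
\end{description}
\end{defi}

Under (V), that subspace and its complex conjugate span the whole space, and
$\cM$ preserves a definite form on each. Thus (V) is an open condition, and it
implies that the solutions of \eqref{eq:vert} are bounded. Since $g$ is an
isometry, \ref{nr:test} and \eqref{eq:index} give the following.

\begin{lemma}\label{nr:growth}
Along a minimal orbit of a stable $k$-dimensional phase torus all solutions of
the spatial linearized equations are $O(|t|)$, and the bounded ones have
codimension at most $k$.
\end{lemma}

\section{Transitive components and binaries}
\label{sec:binaries}

Choose a cycle of $\sigma$ of length $p$. Label its bodies by $a\in\ZZ/p$, with
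$\sigma a=a+1$, and let $M$ be their common mass. We replace each of them by
two bodies of total mass $M$, in one of two ways.
\begin{description}
\item[Splitting.] Here $p=1$. The two new bodies have arbitrary masses of sum
$M$, and both are fixed by the new permutation. We put $\vartheta=0$.
\item[Doubling.] Here $2p$ divides $N$. The new bodies have mass $M/2$ and form
a cycle of length $2p$. We put $\vartheta=\pi/p$.
\end{description}
Let $z$ be the state of the old system and $c_j$ its positions, so that $c_a$
is now the centre of mass of a binary. Let $u_a$ be the relative vector of that
binary and $\mu$ its reduced mass. In a doubling the new positions are
\[
x_a=c_a+\tfrac12u_a\quad(a\in\ZZ/2p),\qquad c_{a+p}=c_a,\quad u_{a+p}=-u_a .
\]
The frequency and the radius of the binaries will be
\begin{equation}\label{eq:eps}
\omega=\eps^{-3}\in\beta+\vartheta+2\pi\ZZ,\qquad r=M^{1/3}\eps^2,
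\end{equation}
with $\eps\to0^+$. Write $u_a=r\hat u_a$, $\dot u_a=r\omega\hat u_a'$, and let
$(\Lambda_a,\lambda_a,w_a)$ be the Poincar\'e variables of
$(\hat u_a,\hat u'_a)$. With $\kappa=\mu M^{2/3}$, the Poisson bracket is
$\{\,,\}_z+(\kappa\eps)^{-1}\{\,,\}_u$ and the Hamiltonian is
\[
H=H_0(z)-\kappa\eps^{-2}\sum_a\frac1{2\Lambda_a^2}
-\sum_a\cR_a-\sum_{a<b}\cR_{ab}.
\]
The sums run over $0,\dots,p-1$, and $H_0$ is the old Hamiltonian. The term
$\cR_a$ depends on $c$ and $u_a$, and vanishes for $u_a=0$. The term $\cR_{ab}$
depends on $c,u_a,u_b$, and vanishes if $u_a=0$ or $u_b=0$. Throughout, $z$
stays in a compact set of the old phase space, and the expansions of this
section hold together with their derivatives. Put
\[
A_a=\sum_{j\neq a}\frac{m_j}{|c_j-c_a|^3},\qquad
K_a=\sum_{j\neq a}\frac{m_j(c_j-c_a)^2}{|c_j-c_a|^5},
\]
where $j$ runs over all the other old bodies. Expanding
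$|1+s|^{-1}=(1+s)^{-1/2}(1+\bar s)^{-1/2}$ we find
\begin{equation}\label{eq:quadrupole}
\cR_a=\kappa\eps^4\cR_a^0+O(\eps^6),\qquad
\cR^0_a=\tfrac14A_a|\hat u_a|^2+\tfrac34\re(\bar K_a\hat u_a^2).
\end{equation}
The terms $\cR_{ab}$ occur only in a doubling. They are even in $u_a$ and in
$u_b$, so $\cR_{ab}=\eps^8\cR^0_{ab}+O(\eps^{12})$.

Let $[\,\cdot\,]$ denote the mean over a simultaneous shift of all the
$\lambda_a$, and put $W=\sum_{a<b}[\cR^0_{ab}]$. When $w=0$, the only quartic
term of $|1+s|^{-1}$ that contributes to $W$ is $\frac9{64}|s|^4$. Hence, for
$w=0$ and all $\Lambda_a=1$,
\begin{equation}\label{eq:W}
W=\kappa\gamma\sum_{a<b}
\frac{2+\cos2(\lambda_a-\lambda_b)}{|c_a-c_b|^5},
\end{equation}
where $\gamma>0$ is a constant.

\begin{lemma}\label{nr:normal}
There is a canonical transformation commuting with $g$, which moves $z$ by
$O(\eps^7)$ and $(\Lambda,\lambda,w)$ by $O(\eps^6)$, after which
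\begin{align*}
H={}&H_0(z)-\kappa\eps^{-2}\sum_a\frac1{2\Lambda_a^2}
-\eps^4\sum_aV_a(z,\Lambda_a,w_a,\eps)-\eps^8W\\
&+\eps^8O(|\Lambda-1|^2)+O(\eps^{12}).
\end{align*}
Here $V_a(z,\Lambda_a,0,0)=\frac\kappa4A_a\Lambda_a^4$. The function $V_a$ is
even in $w_a$ for $\eps=0$, and in a doubling for all $\eps$. At $w=0$,
$\Lambda=1$ the transformation adds to $|\hat u_a|$ the quantity
\begin{equation}\label{eq:hill}
\eps^6\bigl(\tfrac12A_a-\re(\bar K_ae^{2\ii\lambda_a})\bigr)+O(\eps^7).
\end{equation}
\end{lemma}
\begin{proof}
Let $\cD=\sum\Lambda_a^{-3}\partial_{\lambda_a}$ and
$\partial=\sum\partial_{\lambda_a}$. The time-one map of a Hamiltonian
$\eps^{j+3}\chi$ moves $z$ by $O(\eps^{j+3})$ and the other variables by
$O(\eps^{j+2})$. To first order it adds $-\eps^j\cD\chi$ to the Keplerian part
of $H$. For $j=4,\dots,11$ in turn, let $h$ be the coefficient of $\eps^j$ in
the current Hamiltonian, and solve $\cD\chi=h-[h]$ with $[\chi]=0$. For a term
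of $h$ involving one binary this is done exactly, by one integration. For a
term involving two binaries we take
\[
\chi=\partial^{-1}\bigl(1-(\cD-\partial)\partial^{-1}\bigr)(h-[h]),
\]
and put the error, which is $O(|\Lambda-1|^2)$, in the remainder.

Modulo $\eps^{12}$, such a step can create only three kinds of new terms.
\begin{enumerate}
\item The term $\eps^{j+3}\{H_0,\chi\}_z$. It has zero mean and involves the
same binaries as $\chi$.
\item The $u$-brackets of the generator with terms of order $l\geq4$. They have
order $j+l+2$. If this is less than $12$, then $j,l<8$, both factors are sums
of one-binary terms, and so is the bracket.
\item The $z$-brackets with such terms. They have order $j+l+3$, which is less
than $12$ only for $j=l=4$. In that case both factors depend on $z$ through the
positions alone, and the bracket vanishes.
\end{enumerate}
So the only two-binary terms that we meet are the $\cR^0_{ab}$, at order $8$,
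and a term of zero mean at order $11$. This gives the stated form of $H$, with
$V_a=\kappa[\cR_a^0]$ at $\eps=0$. All the steps commute with $g$. In a doubling
they also commute with each map $u_a\mapsto-u_a$, which is
$(\lambda_a,w_a)\mapsto(\lambda_a+\pi,-w_a)$. That map preserves $\cR_a^0$ in
both cases, and the claims on parity follow.

Only the step $j=4$ contributes to \eqref{eq:hill}. Dropping the index $a$, it
adds to $\Lambda$ and $w$ the zero-mean primitives in $\lambda$ of
$\eps^6\partial_\lambda\cR^0$ and $2\ii\eps^6\partial_{\bar w}\cR^0$. By
\eqref{eq:kepler} and \eqref{eq:quadrupole} these are $\eps^6$ times
\[
\delta\Lambda=\tfrac34\re(\bar Ke^{2\ii\lambda}),\qquad
\delta w=-\tfrac12Ae^{\ii\lambda}+\tfrac14\bar Ke^{3\ii\lambda}
+\tfrac94Ke^{-\ii\lambda}.
\]
Then $\delta|\hat u|=2\,\delta\Lambda-\re(e^{-\ii\lambda}\delta w)$ gives
\eqref{eq:hill}.
\end{proof}

Formula \eqref{eq:hill} is the classical variation of lunar theory.

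\section{Averaged equations and the second variation}
\label{sec:averaging}

Assume that the old system has a phase torus $\cT$. In the variables of
\ref{nr:normal} put
\[
\Lambda_a=1+\eps^3v_a,\qquad \lambda_a=\omega t+a\vartheta+\psi_a .
\]
The variables $v_a,\psi_a$ are $p$-periodic in $a$. The binaries contribute
\begin{equation}\label{eq:form}
\kappa\eps\sum_a d\im w_a\wedge d\re w_a+\kappa\eps^4\sum_a dv_a\wedge d\psi_a
\end{equation}
to the symplectic form. For bounded $v$ the Hamiltonian becomes
\begin{equation}\label{eq:ham}
\cH=H_0(z)+\kappa\eps^4\sum_a\bigl(-\tfrac32v_a^2+\eps^3O(v_a^3)\bigr)
-\eps^4\sum_aV_a-\eps^8W+O(\eps^{12}).
\end{equation}
The first sum depends only on $v$ and $\eps$. Time appears only in the last
term, whose estimate is uniform in $t$ and holds with derivatives in
$(z,w,\psi,v)$. The equations of motion are
\begin{equation}\label{eq:motion}
\begin{aligned}
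\dot z&=X_{H_0}(z)+O(\eps^4), &\quad
\dot w_a&=O(\eps^3|w|+\eps^4),\\
\dot v_a&=O(\eps^4), &\quad
\dot\psi_a&=-3v_a-\eps^3A_a+O(\eps^3v_a^2+\eps^3|w|+\eps^4).
\end{aligned}
\end{equation}
In a doubling, by parity, $\dot w_a=O(\eps^3|w|+\eps^7)$.

Let $\Pi$ denote the shift $(\Pi\xi)_a=\xi_{a+1}$. It acts on $\psi$, $v$ and
$w$ as a real orthogonal matrix with eigenvalues in $Z$ (in a doubling,
$w_{a+p}=-w_a$). By \eqref{eq:eps} and \eqref{eq:ham}, the map $F_\eps$ of the
new system converges in $C^1$ to
\begin{equation}\label{eq:limit}
(z,w,\psi,v)\mapsto
\bigl(F(z),\ e^{-\ii\beta}\Pi^{-1}w,\ \Pi^{-1}(\psi-3v),\ \Pi^{-1}v\bigr).
\end{equation}
Take $\re w$ and $\psi$ as positions. The two new factors of \eqref{eq:limit}
are then twists, with
\begin{equation}\label{eq:blocks}
Q^w_\zeta=\frac{2\cos\beta-\zeta\Pi-\zeta^{-1}\Pi^{-1}}{\sin\beta},\qquad
Q^\psi_\zeta=-\frac{2-\zeta\Pi-\zeta^{-1}\Pi^{-1}}3 .
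\end{equation}

To compute indices we need canonical variables. We call \emph{balanced} the
variables $z$, $(\kappa\eps)^{1/2}w$, $\kappa^{1/2}\eps^2\psi$ and
$\kappa^{1/2}\eps^2v$. In these variables the Hessian of $\eps^4V_a$ is
$O(\eps^3)$, because $V_a$ does not depend on $\psi$ and depends on $v$ through
$\eps^3v$. The Hessian of the last two terms of \eqref{eq:ham} is $O(\eps^4)$.
Hence \emph{$dF_\eps$ converges to the differential of \eqref{eq:limit} in the
balanced variables as well}.

\begin{lemma}\label{nr:torus}
For small $\eps$ the new system has a phase torus $\cT_\eps$ of dimension
$\dim\cT+1$. Its index is the sum of $\ind\cT$, of the index of $Q_1^w$, and of
$p-1$. Every sequence of minimal orbits of $\cT_\eps$ with $\eps\to0$ has a
subsequence along which $z(t)$ converges uniformly on bounded intervals to a
minimal orbit of $\cT$.
\end{lemma}
\begin{proof}
Add $\psi_0$ to the angles $\phi$, and add $\re w$ and the differences
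$\psi_a-\psi_0$ to the variables $y$, with the momenta given by
\eqref{eq:form}. The matrix $Q_1^w$ is invertible by \eqref{eq:beta}, and
$Q^\psi_1$ is negative definite on $\{\psi_0=0\}$. So the torus
\[
\cT\times\{w=0,\ v=0,\ \psi_0=\dots=\psi_{p-1}\}
\]
is a nondegenerate solution of the equations in \ref{defi:torus} for the map
\eqref{eq:limit}. The implicit function theorem, applied in the variables
$(z,w,\psi,v)$, continues it to a torus $\cT_\eps$. The second condition of
\ref{defi:torus} and the value of the index follow from the convergence of
$dF_\eps$ in balanced variables. Finally $df_\eps\to df$ uniformly, where $f$
is regarded as independent of $\psi_0$. Hence minimum points of $f_\eps$
accumulate only at minimum points of $f$.
\end{proof}

For a collisionless path $c(t)$ satisfying \eqref{eq:equi} we have
$A_a(t)=A_0(t+a)$, so $A_0$ is $p$-periodic. Let $\langle A_0\rangle$ be its
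time average, and let $B$ be the primitive of $A_0-\langle A_0\rangle$ with
zero average. Below, the true centres of the binaries and the positions in the
normalized variable $z$ may be interchanged, since they and their momenta
differ by $O(\eps^7)$.

\begin{lemma}\label{nr:shape}
Along the minimal orbits of $\cT_\eps$ we have $v=O(\eps^3)$, $w=O(\eps^4)$,
$u_a=re^{\ii\lambda_a}(1+O(\eps^4))$, $\dot\lambda_a=\omega+O(\eps^3)$ and
\begin{equation}\label{eq:phases}
\lambda_d-\lambda_0=d\vartheta-\eps^3\bigl(B(t+d)-B(t)\bigr)+O(\eps^4).
\end{equation}
In a doubling, moreover, $w=O(\eps^7)$, $u_a=re^{\ii\lambda_a}(1+O(\eps^6))$
and
\begin{equation}\label{eq:tide}
\frac{M}{2|u_a|^3}=\mathrm{const}-\tfrac34A_a
+\tfrac32\re(\bar K_ae^{2\ii\lambda_a})+O(\eps).
\end{equation}
\end{lemma}
\begin{proof}
We have $w(1)=e^{\ii\beta}\Pi w(0)$, and $1$ is not an eigenvalue of
$e^{\ii\beta}\Pi$. So $\sup|w|\leq C\sup|\dot w|$, and \eqref{eq:motion} gives
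the bounds on $w$. By equivariance $\psi_a(t)=\psi_0(t+a)$ and
$v_a(t)=v_0(t+a)$. As $\dot\psi_0$ is small, $\psi_0$ is $p$-periodic as a real
function. The function $v_0$ is constant up to $O(\eps^4)$. Averaging the last
equation of \eqref{eq:motion} over a period gives
$3v_0=-\eps^3\langle A_0\rangle+O(\eps^4)$. Hence
$\dot\psi_0=-\eps^3\dot B+O(\eps^4)$, which proves \eqref{eq:phases}. Also
$\Lambda_a=1+O(\eps^6)$ is constant up to $O(\eps^7)$. The remaining formulas
follow from \eqref{eq:kepler}, \eqref{eq:hill} and $M/r^3=\eps^{-6}$.
\end{proof}

\begin{defi}\label{defi:locked}
For a cycle of length $p$ along such a path $c(t)$, put
\begin{gather*}
J_d=\int_0^p\frac{dt}{|c_d-c_0|^5},\qquad
\Gamma=\int_0^p\frac{B(t+1)-B(t)}{|c_1-c_0|^5}\,dt,\\
\Sigma(\zeta)=\sum_{d=1}^{p-1}|1-\zeta^d|^2J_d\cos\frac{2\pi d}p .
\end{gather*}
The cycle is \emph{locked} if $\Sigma(\zeta)<0$ for all $p$-th roots of unity
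$\zeta\neq1$, with one exception: for $p=4$ and $\zeta=-1$, where $\Sigma$
vanishes identically, we require $\Gamma<0$ instead.
\end{defi}

Cycles of length $1$ or $2$ are always locked.

\begin{propo}\label{nr:step}
Assume that $\cT$ is stable, and that the chosen cycle is locked along all its
minimal orbits. Then $\cT_\eps$ is stable for all small $\eps$.
\end{propo}
\begin{proof}
It suffices to prove (H) and (V) along a sequence of minimal orbits converging
as in \ref{nr:torus}. In balanced variables the matrix $Q^\eps_\zeta$ of
$dF_\eps$ tends to $Q_\zeta\oplus Q_\zeta^w\oplus Q_\zeta^\psi$, where
$Q_\zeta$ belongs to the limit orbit.

The eigenvalues of $Q^w_{e^{\ii\theta}}$ are
$2(\cos\beta-\cos(\theta+\eta))/\sin\beta$, where $e^{\ii\eta}\in Z$ runs over
the $p$ eigenvalues of $\Pi$. Each vanishes only at $\theta=\pm\beta-\eta$, and
is increasing at $\beta-\eta$. So this block is invertible at the test points
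and contributes $2p$ to $\nu$. The block $Q_\zeta^\psi$ is negative definite if
$\zeta^p\neq1$. If $\zeta^p=1$ it has index $p-1$, and its kernel is spanned by
the vector $e=(\zeta^{-a})_a$. So it also contributes $2p$. The limit therefore
has $\nu=2(D+2p)$, which is the dimension of the new phase space.

We must show that $Q^\eps_\zeta$ has the same index as its limit at each test
point, and is invertible there if $\zeta\neq1$. This is clear if
$\zeta^p\neq1$. For $\zeta=1$ it follows from \eqref{eq:index} and
\ref{nr:torus}. There remains the case $\zeta^p=1$, $\zeta\neq1$, which occurs
only in a doubling. The limit form is then nondegenerate on $e^\perp$, and we
have to prove that the Schur complement
\[
q=\bar e\cdot Q^\eps_\zeta e+O(|Q^\eps_\zeta e|^2)
\]
is positive.

Let $E$ be the constant vector whose balanced $\psi$-component is $e$ and whose
other components vanish. Only the last two terms of \eqref{eq:ham} depend on
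$\psi$, so $\cH''E=O(\eps^4)$. Thus $E$ solves the linearized equations up to
$O(\eps^4)$. Since $\Pi^{-1}e=\zeta e$, we get
$dF_\eps E=\zeta E+O(\eps^4)$. Let $\xi(t)$ be the linearized solution such
that $\xi(0)$ has the positions of $E$ and $dF_\eps\xi(0)$ has those of
$\zeta E$. The limit map is a twist, so $\xi(t)=E+O(\eps^4)$ on $[0,1]$. Now
\eqref{eq:Q} gives $Q^\eps_\zeta e=O(\eps^4)$ and, with $\xi_v$ the
$v$-component of $\xi$,
\begin{align*}
\bar e\cdot Q^\eps_\zeta e=\bar e\cdot\bigl(\xi_v(1)-\xi_v(0)\bigr)
&=-\int_0^1\cH''(\bar E,\xi)\,dt\\
&=-\int_0^1\cH''(\bar E,E)\,dt+O(\eps^8).
\end{align*}
By \ref{nr:shape} we may use \eqref{eq:W} to evaluate the last integral. With
the equivariance of the orbit we obtain
\[
q=-2\gamma\eps^4\sum_{d=1}^{p-1}|1-\zeta^d|^2
\int_0^p\frac{\cos2(\lambda_d-\lambda_0)}{|c_d-c_0|^5}\,dt+O(\eps^8).
\]
By \eqref{eq:phases}, $q=-2\gamma\eps^4(\Sigma(\zeta)+o(1))$, where $\Sigma$
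refers to the limit orbit. If $p=4$ and $\zeta=-1$, only $d=1$ and $d=3$
contribute, and by equivariance they contribute equally. In this case
\eqref{eq:phases} gives
\[
\cos2(\lambda_1-\lambda_0)=2\eps^3\bigl(B(t+1)-B(t)\bigr)+O(\eps^4),
\]
so that $q=-32\gamma\eps^7(\Gamma+o(1))$. As the cycle is locked, $q>0$ in all
cases. This proves (H).

For (V), use the heights $h^c$ of the old bodies and the relative heights $s_a$
in the binaries. The kinetic energy splits. The potential energy of
\eqref{eq:vert} is the sum of $\frac12\sum_a\mu M|u_a|^{-3}s_a^2$ and of a
quadratic form with bounded coefficients, whose restriction to $s=0$ tends to
the old one. By \ref{nr:shape}, $M|u_a|^{-3}=\omega^2+O(\eps\omega)$. In the
variables $(h^c,\dot h^c,\omega^{1/2}s,\omega^{-1/2}\dot s)$ the coefficients
of the system therefore differ by $o(1)$ from those of the direct sum of the
old vertical system and $\ddot s=-\omega^2s$. The flow of this sum is uniformly
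bounded on $[0,1]$. By variation of constants, $\cM$ tends to the corresponding
direct sum. On the solutions $s=e^{\ii\omega t}s^0$ the Hermitian form is
positive, and the second summand acts as
$e^{\ii(\beta+\vartheta)}\Pi^{-1}$, whose eigenvalues are in $e^{\ii\beta}Z$.
So (V) holds in the limit, and hence for small $\eps$.
\end{proof}

\section{Transitive components of groups with stable orbits}
\label{sec:proof}

It remains to show that a doubled cycle is locked, so that it can be doubled
again. We mark with ${}^+$ the quantities that refer to the new cycle, of
length $2p$, along a minimal orbit of $\cT_\eps$.

Up to a rotation, the time shift $t\mapsto t+p$ preserves the set of old bodies,
fixes the $c_a$ and changes the sign of the $u_a$. We use the subscripts $e$
and $o$ for the even and odd parts of a $2p$-periodic function under this
shift. For $0<d<p$ let
\[
R=c_d-c_0,\qquad \Delta=|x_{d+p}-x_0|^{-5}-|x_d-x_0|^{-5}.
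\]
From $|1+s|^{-5}=1-5\re s+\frac{25}4|s|^2+\frac{35}4\re s^2+O(|s|^3)$ we get
\begin{equation}\label{eq:Delta}
\begin{aligned}
\Delta_o&=5|R|^{-5}\re(u_d/R)+O(r^3),\\
\Delta_e&=\tfrac{25}4|R|^{-7}\re(u_0\bar u_d)
+\tfrac{35}4|R|^{-5}\re(u_0u_d/R^2)+O(r^4).
\end{aligned}
\end{equation}
We shall use that the Riemann--Lebesgue lemma holds uniformly on compact sets
of continuous functions.

\begin{lemma}\label{nr:lock}
If $\zeta^p=-1$, then $\Sigma^+(\zeta)<0$ for small $\eps$. If $p\geq4$, then
for small $\eps$ the new cycle is locked along all minimal orbits of
$\cT_\eps$.
\end{lemma}
\begin{proof}
If $\zeta^p=-1$, the term $d=p$ of $\Sigma^+(\zeta)$ is $-4J_p^+$. It tends to
$-\infty$, while the other terms are bounded.

Let $\zeta^p=1$, $\zeta\neq1$. Then the term $d=p$ vanishes, and we pair $d$
with $d+p$:
\[
\Sigma^+(\zeta)=-\sum_{d=1}^{p-1}|1-\zeta^d|^2
\,(J^+_{d+p}-J^+_d)\cos\frac{\pi d}p .
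\]
The difference $J^+_{d+p}-J^+_d$ is the integral of $\Delta_e$ over $[0,2p]$.
By \ref{nr:shape}, $\re(u_0\bar u_d)=r^2(\cos(\pi d/p)+o(1))$, while the term
in $u_0u_d$ oscillates and contributes $o(r^2)$. Hence
\[
\Sigma^+(\zeta)=-\frac{25}4r^2\sum_{d=1}^{p-1}|1-\zeta^d|^2
\cos^2\frac{\pi d}p\int_0^{2p}\frac{dt}{|c_d-c_0|^7}+o(r^2).
\]
All terms of the sum are nonnegative, and for $p\geq4$ the term $d=1$ is
bounded away from zero.
\end{proof}

\begin{lemma}\label{nr:four}
Suppose that a fixed body is doubled with parameter $\eps_0$, and that the
resulting cycle of length $2$ is then doubled with parameter $\eps$. If
$\eps_0$ is small, and $\eps$ is small depending on $\eps_0$, the cycle of
length $4$ is locked along all minimal orbits.
\end{lemma}
\begin{proof}
By \ref{nr:lock} we only have to prove that $\Gamma^+<0$. Fix $\eps_0$, let
$\eps\to0$ along a sequence as in \ref{nr:torus}, and use \eqref{eq:Delta} with
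$p=2$, $d=1$. By equivariance
\[
\Gamma^+=\int_0^4\Delta B^+\,dt
=\int_0^4(\Delta_oB_o^++\Delta_eB_e^+)\,dt .
\]
In $A_0^+$ we separate the term $M/(2|u_0|^3)$, which is given by
\eqref{eq:tide}, and expand the others in $u$. With
$K'=\sum_{j\neq0}m_j(c_j-c_0)|c_j-c_0|^{-5}$ this yields
\begin{equation}\label{eq:Bplus}
\begin{aligned}
\dot B^+_o&=\tfrac32\re(\bar K'u_0)+O(r^3),\\
\dot B^+_e&=\tfrac14\dot B+\tfrac32\re(\bar K_0e^{2\ii\lambda_0})+O(\eps).
\end{aligned}
\end{equation}
In particular $B_o^+/r$ and $B_e^+$ are bounded in $C^1$, and $B^+_e\to B/4$.
The remainders in \eqref{eq:Delta}, and the errors made in replacing $u_a$ by
$re^{\ii\lambda_a}$, contribute $O(r^4)=o(r^2\eps^3)$ to $\Gamma^+$.

By \eqref{eq:phases},
$\cos(\lambda_1-\lambda_0)=\eps^3(B(t+1)-B(t))+O(\eps^4)$. This determines the
contribution of the first term of $\Delta_e$. The other two terms in
\eqref{eq:Delta} oscillate, and we integrate them by parts. Put
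\[
\Phi_o=5r\eps^3|R|^{-5}\re\frac{e^{\ii\lambda_1}}{\ii R},\qquad
\Phi_e=\frac{35}8r^2\eps^3|R|^{-5}
\re\frac{e^{\ii(\lambda_0+\lambda_1)}}{\ii R^2}.
\]
These functions are $4$-periodic. Their derivatives are the two terms in
question, plus terms containing $\dot R$ or $\dot\lambda_a-\omega$. The extra
terms contribute $o(r^2\eps^3)$, by the Riemann--Lebesgue lemma and
\ref{nr:shape}. So the oscillating terms contribute
\[
-\int_0^4(\Phi_o\dot B_o^++\Phi_e\dot B_e^+)\,dt+o(r^2\eps^3).
\]
Insert \eqref{eq:Bplus}, use $e^{\ii\lambda_1}=\ii e^{\ii\lambda_0}+o(1)$, and
average over $\lambda_0$. We find that $\Gamma^+/(r^2\eps^3)$ tends to
\begin{equation}\label{eq:gamma}
\int_0^4\Bigl(-\frac{15}4\re\frac{K'}{R|R|^5}
-\frac{105}{32}\re\frac{K_0}{R^2|R|^5}
+\frac{25}{16}\,\frac{(B(t+1)-B(t))B(t)}{|R|^7}\Bigr)dt ,
\end{equation}
evaluated on a minimal orbit of the first doubling.

Now let $\eps_0\to0$, and let $r_0$ be the radius of that doubling. Uniformly
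on its minimal orbits, $|R|=r_0(1+o(1))$ and
\[
K'=MR|R|^{-5}+O(1),\quad K_0=MR^2|R|^{-5}+O(1),\quad A_0=M|R|^{-3}+O(1).
\]
By \eqref{eq:tide}, applied to the first doubling, $|R|^{-3}$ is constant up to
$O(1)$. Hence $B=O(1)$, and \eqref{eq:gamma} equals
$-\frac{225}8Mr_0^{-10}(1+o(1))$. It is negative for small $\eps_0$.
\end{proof}

\begin{proof}[Proof of Theorems \ref{theo:A} and \ref{theo:B}]
Choose $\sigma$, $N$ and $\beta$ as in section~\ref{sec:symm}. Start with a
single body carrying the total mass. Its phase space is a point, which is a
stable phase torus. By successive splittings we obtain one fixed body for each
cycle of $\sigma$, with the total mass of that cycle. Then we take these bodies
one at a time, and double each repeatedly until its cycle has the prescribed
length.

At every step the cycle to be replaced is locked along all minimal orbits,
provided the parameters of the preceding steps were small enough. For lengths
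$1$ and $2$ this is automatic, for length $4$ it is \ref{nr:four}, and for
greater lengths it is \ref{nr:lock}. By \ref{nr:step} every step produces a
stable phase torus. The minimal orbits of the last one are collisionless
solutions of \eqref{eq:equi}, and \ref{nr:growth} applies to them. When the
last parameter tends to $0$, so does the ratio between the least and the
greatest mutual distance, because $n\geq3$. Hence infinitely many of these
orbits are distinct, and Theorem~\ref{theo:B} is proved.

Theorem~\ref{theo:A} is the case in which $\rho=1$ and $\sigma$ is a cycle of
length $|G|=2^k$. There are then $k$ steps, so the last phase torus has
dimension $k$.
\end{proof}

\section{A few examples}
\label{sec:examples}

\begin{example}
Let $n=2^k$, $\sigma i=i+1$ and $\beta=2\pi/3$. Condition \eqref{eq:equi} gives
$x_i(t+3)=x_{i+3}(t)$, so the solutions are choreographies of period $3n$ on a
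curve with threefold rotational symmetry. The bodies are the leaves of a
complete binary tree. The $2^{j-1}$ binaries of generation $j$ turn on nearly
circular orbits, with frequencies
\[
\omega_j\in\frac{2\pi}3+\frac{\pi}{2^{j-1}}+2\pi\ZZ,\qquad
0<\omega_1\ll\dots\ll\omega_k .
\]
For $k=2$ the two small binaries stay nearly perpendicular. For $k=3$ the four
smallest binaries point in directions that are nearly $\pi/4$ apart.
\end{example}

\begin{example}
For any number $n\geq3$ of equal masses, take $\rho=1$ and a permutation
$\sigma$ with one cycle for each nonzero binary digit of $n$. We obtain
spectrally stable periodic orbits in which the $n$ bodies travel on at most
$1+\log_2n$ closed curves. If there are two or more cycles, the action is not
coercive on the equivariant loops, by \cite[Proposition 4.1]{FT}.
\end{example}

\begin{example}
If the masses are pairwise distinct, all transitive components are points. So
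Theorem~\ref{theo:B} applies to every group of cyclic type with trivial core.
For all masses it applies to the anti-symmetry $x(t+T/2)=-x(t)$.
\end{example}

\begin{remark}\label{rem:last}
A symmetry of a motion that keeps a fixed binary hierarchy acts as an
automorphism of a rooted binary tree, and so its cycles have lengths that are
powers of two. For such motions the condition in Theorem~\ref{theo:B} is
therefore necessary. A stable choreography with, say, five bodies would need a
different mechanism, and we do not know whether one exists. For $k\geq3$ we
also do not know whether the minimum of the reduced action is nondegenerate
modulo rotations and time translations. This is why Theorem~\ref{theo:A} leaves
room for up to $k$ directions of linear growth.
\end{remark}

\end{document}
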